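\documentclass[oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,booktabs,array}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\LGr}{\mathrm{LGr}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\tr}{tr}

\title[Rationality of real Fano threefolds]{A Necessary and Sufficient Rationality Criterion for Real Fano Threefolds}
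\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth real Fano threefold with a real point is rational if and only if all its complex deformations with a compatible real structure have connected real locus, and we make this explicit in each of the 105 families. The condition is necessary for every smooth threefold. It is not sufficient in general, which answers a question of Fanelli and Mangolte.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A smooth projective real variety which is rational over $\R$ has a nonempty connected real locus. Comessatti \cite{Com} proved the converse for geometrically rational surfaces. In dimension three the converse is false \cite{BW20}, even for Fano threefolds \cite{HT,BW23}. Fanelli and Mangolte recovered a part of it by looking at a whole deformation class. Write $s_X$ for the largest number of connected components of $Y(\R)$, where $Y$ runs over the smooth real varieties with $Y_\C$ deformation equivalent to $X_\C$.

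\begin{mainthm*}[Fanelli--Mangolte {\cite[Theorem~4.3]{FM}}]
A geometrically rational smooth real Fano threefold $X$ which has a real point and satisfies $s_X=1$ is rational.
\end{mainthm*}

The number $s_X$ depends only on $X_\C$. So the condition $s_X=1$ is not necessary, and it cannot separate the rational members of a family from the irrational ones. Intermediate Jacobians achieve this separation for intersections of two quadrics \cite{HT,BW23} and for the other real Fano threefolds of Picard rank one in the geometrically rational families \cite{KP23,KP24}. For double covers of $\P^1\times\P^2$ branched in bidegree $(2,2)$ the results of \cite{JJ,FJSVV} are partial. For divisors of degree $(1,1,1,1)$ in $(\P^1)^4$, the forms of Picard rank two with connected real locus are studied in \cite[\S4]{CTZ}, and their rationality is left undecided there.

We refine $s_X$ by counting only the \emph{companions} of $X$. These are the varieties $Y$ as above which are polarized deformations of $X$, have the same Galois action on the Picard group, and satisfy one condition on the Stiefel--Whitney classes of real line bundles (Definition~\ref{def:comp}). The resulting number $s^*_X$ satisfies
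\[
\#\pi_0(X(\R))\le s^*_X\le s_X .
\]

\begin{mainthm*}[= Theorem~\ref{thm:main}]
Let $X$ be a smooth real Fano threefold with $X(\R)\neq\varnothing$. The following are equivalent:
\begin{enumerate}
\item $X$ is rational over $\R$;
\item $s^*_X=1$;
\item $X$ satisfies the condition listed for its family in Table~\ref{tab:recap}.
\end{enumerate}
\end{mainthm*}

Geometric rationality is not assumed. The conditions in Table~\ref{tab:recap} are topological, so rationality of smooth real Fano threefolds is invariant under real deformation. We also determine which half of the equivalence survives without the Fano hypothesis.

\begin{mainthm*}[= Theorems~\ref{thm:nec} and \ref{thm:counter}]
Every smooth projective threefold $X$ which is rational over $\R$ satisfies $s^*_X=1$. On the other hand, there is a geometrically rational smooth real threefold $X$ with $X(\R)\ne\varnothing$ and $s_X=1$ which is not rational.
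\end{mainthm*}

The second statement answers \cite[Question~4.18]{FM} in the negative. The threefold is a conic bundle whose irrationality is due to Benoist and Pirutka \cite{BP}. It was suggested as a test case in \cite[Remark~4.17]{FM}, and what we prove is that $s_X=1$.

The first statement rests on a parity argument. No real rational curve passes through general points of two different components of a real locus. Hence, on a variety with disconnected real locus, the rational curves through two such points come in conjugate pairs. A rational threefold, however, has an iterated blow-up on which the number of these curves in some class is one. We show that the centres of the blow-ups can be moved, as symplectic surfaces, until they are real for the real structure of a companion.

Two-point Gromov--Witten invariants of rationally connected threefolds were studied by Voisin \cite{Voi} and Tian \cite{Tia}, following Koll\'ar. Counting with real almost complex structures comes from Welschinger \cite{Wel}, and the flexibility of symplectic surfaces is an instance of Gromov's $h$-principle \cite[\S3.4.2]{Gro}. Gromov--Witten theory also obstructs rationality through the atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, which apply over nonclosed fields too; see also \cite{Cai,CCKKM}. Our argument uses neither the quantum connection nor a blow-up formula.

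Section~\ref{sec:obs} establishes the obstruction. Section~\ref{sec:ex} constructs real Fano threefolds with disconnected real locus. The theorems above are proved in Section~\ref{sec:crit}, and Section~\ref{sec:table} contains the table.

Threefolds are projective and geometrically integral. Families of Fano threefolds are numbered $m.n$ after Mori and Mukai \cite{MM}, as in \cite{FM}. We write $\sigma$ for complex conjugation. The generator of $G=\Gal(\C/\R)$ acts on $H^2$ by $-\sigma^*$ and on $H_2$ by $-\sigma_*$, which agrees with its action on divisors and curves. If $X_\C$ is rationally connected, then $X(\C)$ is simply connected and $\Pic(X_\C)=H^2(X(\C),\Z)$. If $X(\R)\neq\varnothing$, then $\Pic(X)=\Pic(X_\C)^G$.

\section{An obstruction from disconnected fixed loci}\label{sec:obs}

In this section $(M,\omega)$ is a closed simply connected symplectic manifold of real dimension six, and $\tau$ is an involution with $\tau^*\omega=-\omega$. Its fixed locus $M^\tau$ is Lagrangian.

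\subsection{Spheres through two points}

For $\beta\in H_2(M,\Z)$ with $c_1(\beta)=4$, let $N_\beta\in\Z$ be the Gromov--Witten invariant counting spheres of class $\beta$ through two points \cite[\S7.1]{MS}. We need only the following property. Suppose that, for some compatible almost complex structure and some pair of distinct points, every genus zero stable map of class $\beta$ through these points has irreducible domain, is simple, and is regular as a solution of the constrained problem. Then the number of these maps is finite and congruent to $N_\beta$ modulo $2$.

\begin{lemma}\label{lem:parity}
If $M^\tau$ is disconnected, $c_1(\beta)=4$ and $\tau_*\beta=-\beta$, then $N_\beta$ is even.
\end{lemma}

\begin{proof}
Fix $p,q$ in different components of $M^\tau$, and consider compatible structures $J$ with $\tau^*J=-J$. Call a simple $J$-holomorphic sphere \emph{real} if its image is $\tau$-invariant. In this case $\tau$ lifts to an antiholomorphic involution of the domain, whose fixed set is empty or a circle.

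We recall why transversality holds. Take finitely many simple spheres with distinct images and distinct marked points, the whole collection being $\tau$-invariant. When both the maps and $J$ vary, the linearization of the Cauchy--Riemann equation together with the evaluation at the marked points is surjective \cite[Propositions~3.2.1 and~3.4.2]{MS}. This linear map is equivariant, so by averaging it is surjective on invariant parts. The index of the invariant part of the Cauchy--Riemann operator is half the total index. By the Sard--Smale theorem, for generic $J$ all spaces of such collections with incidence conditions are regular of the expected dimension. Explicitly:
\begin{itemize}
\item a simple sphere with $c_1=d$ depends on $d$ real parameters if it is real, and on $2d$ otherwise;
\item passing through $p$, or through $q$, costs $2$ parameters if it happens at a fixed point of the domain of a real sphere, and $4$ otherwise;
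\item for two spheres which are neither equal nor conjugate, meeting at a point other than $p,q$ costs at least one parameter.
\end{itemize}

Thus every simple sphere has $d\ge0$, and a sphere through $p$ or $q$ has $d\geq2$. A non-real sphere through both has $d\ge4$. A real sphere through both has $d\geq 6$, because the image of its fixed circle cannot contain both $p$ and $q$. Say that a sphere has type $0$ if $d=0$, type $p$ or $q$ if $d=2$ and it contains that point, and type $pq$ if $d=4$ and it contains both. Spheres of these types are isolated, and conjugation preserves the type. Hence a sphere of type $0$ is disjoint from the spheres of the three other types, and a sphere of type $p$ is disjoint from those of type $q$.

Consider a stable map of class $\beta$ through $p$ and $q$, and the simple spheres underlying its components. If none contains both points, there is one of type $p$, one of type $q$, and the rest have type $0$. This contradicts the connectedness of the image. So one of them has type $pq$ and is covered once. Any other would have type $0$, so there is no other. The stable map is therefore a regular simple sphere, and it is not real. Since $\tau_*\beta=-\beta$, conjugation acts freely on the set of these maps.
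\end{proof}

\subsection{Moving symplectic surfaces}

We prove the case of the $h$-principle that we need, by Nash's twisting construction; compare \cite{DL}.

\begin{lemma}\label{lem:twist}
Let $\Sigma$ be a compact surface and let $T$ be a point or $[0,1]$. Let $u_t\colon\Sigma\to M$, $t\in T$, be a smooth family of maps, and let $\alpha_t$ be a smooth family of $1$-forms on $\Sigma$ vanishing near $\partial(\Sigma\times T)$. Then there is a family $u'_t$, equal to $u_t$ near $\partial(\Sigma\times T)$, such that $u'_t$ and $u_t'^*\omega$ are arbitrarily $C^0$-close to $u_t$ and $u_t^*\omega+d\alpha_t$.
\end{lemma}

\begin{proof}
A function with compact support in an open set is a difference of two squares of such functions. So, by a partition of unity, $\alpha$ is a finite sum of terms $\pm\frac12a^2dx$. Here $a$ is supported inside a closed box in the interior of $\Sigma\times T$, with coordinates $x,y$ along $\Sigma$, which $u$ maps into a Darboux chart. We treat the terms one after another.

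The box has dimension at most three, so after a $C^1$-small perturbation $u_y$ does not vanish on it. Choose over the box a field $\Pi$ of symplectic planes in $\R^6$ which are $\omega$-orthogonal to $u_y$. Projection along $\Pi^\omega$ defines a symplectic connection on $\Pi$. Let $e_1,e_2$ be a frame which is parallel in the $y$-direction, with $\omega(e_1,e_2)=\pm1$. Put
\[
e=\cos(Nx)e_1+\sin(Nx)e_2,\quad e'=-\sin(Nx)e_1+\cos(Nx)e_2,\quad u'=u+N^{-1/2}ae .
\]
We have $\omega(e',u_y)=\omega(e',e_y)=0$ and $\omega(e',e)=\mp1$. Hence
\[
\omega(u'_x,u'_y)=\omega(u_x,u_y)\mp aa_y+O(N^{-1/2}),
\]
that is, $u'^*\omega=u^*\omega+d(\pm\frac12a^2dx)+O(N^{-1/2})$. Take $N$ large.
\end{proof}

\begin{lemma}\label{lem:isotopy}
Let $\Gamma_0,\Gamma_1\subset M$ be closed embedded symplectic surfaces. Suppose that their components can be matched so that corresponding ones have the same genus and homology class. Then a Hamiltonian diffeomorphism maps $\Gamma_0$ onto $\Gamma_1$.
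\end{lemma}

\begin{proof}
Parametrize the surfaces by orientation-preserving maps $u_0,u_1\colon \Sigma\to M$. As $M$ is simply connected, there is a homotopy $u_t$, which we take constant near the ends. Choose area forms $\omega_t$ cohomologous to $u_t^*\omega$ and equal to it near the ends. Then $\omega_t-u_t^*\omega=d\alpha_t$ with $\alpha_t=0$ near the ends, and Lemma~\ref{lem:twist} gives a path of symplectic immersions. Since $2+2+1<6$, a generic $C^1$-small perturbation is a path of symplectic embeddings, with images $\Gamma_t$. Let $v_t$ be the component of the velocity which is $\omega$-orthogonal to $\Gamma_t$. The form $\omega(v_t,\cdot)$ vanishes on $T\Gamma_t$, so along $\Gamma_t$ it is the differential of a function vanishing on $\Gamma_t$. These functions generate the required isotopy.
\end{proof}

For a component $L$ of $M^\tau$, put
\[
R(L)=\{c-\tau_*c : c\in H_2(M,L;\Z)\}\subset H_2(M,\Z).
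\]
This subgroup contains $(1-\tau_*)H_2(M,\Z)$, and $\tau_*$ acts on it by $-1$. By the Hurewicz theorem, every class $c$ is represented by a disc.

\begin{lemma}\label{lem:invariant}
Let $\beta\in R(L)$ with $\omega(\beta)>0$, and let $g\ge0$. There is a connected $\tau$-invariant embedded symplectic surface of genus $g$ and class $\beta$ which meets $L$.
\end{lemma}

\begin{proof}
Write $\beta=c-\tau_*c$. Represent $c$ by a disc which maps some open set to a point of $L$, and remove $g$ small discs from this set. We obtain $u\colon(\Sigma,\partial\Sigma)\to(M,L)$, where $\Sigma$ is a sphere with $g+1$ holes. After a homotopy the boundary is an embedded curve $\gamma$ in $L$, and on a collar
\[
u(s,r)=\exp_{\gamma(s)}(rJ\dot\gamma(s)).
\]
Here $J$ is compatible, $\tau^*J=-J$, and $\exp$ refers to the associated metric. A thin collar and its image under $\tau$ fit together to a smooth embedded symplectic surface.

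Since $\int_\Sigma u^*\omega=\frac12\omega(\beta)>0$, there is an area form on $\Sigma$ with this integral which equals $u^*\omega$ near the boundary. It differs from $u^*\omega$ by $d\alpha$, with $\alpha$ supported in the interior. By Lemma~\ref{lem:twist} we may assume that $u$ is a symplectic immersion. By general position away from the boundary, we may also assume that the interior of $\Sigma$ misses $M^\tau$ and embeds in $(M\setminus M^\tau)/\tau$. Then $u(\Sigma)\cup\tau u(\Sigma)$ is the required surface.
\end{proof}

\subsection{Blow-ups}

Let $k$ be $\R$ or $\C$.

\begin{definition}\label{def:obs}
A smooth rationally connected threefold $X$ over $k$ is \emph{obstructed} if $M=X(\C)$ has a K\"ahler form $\omega$ and an antisymplectic involution $\tau$ with disconnected fixed locus such that:
\begin{itemize}
\item[(a)] for some component $L$ of $M^\tau$, the classes of all curves defined over $k$ lie in $R(L)$;
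\item[(b)] if $k=\R$, then $\tau_*=\sigma_*$ on $H_2(M,\Z)$.
\end{itemize}
\end{definition}

The involution $\tau$ need not be antiholomorphic.

\begin{proposition}\label{prop:blowup}
If $X$ is obstructed, so is its blow-up $\pi\colon\tilde X\to X$ along a smooth $k$-irreducible curve $\Gamma$.
\end{proposition}

\begin{proof}
\emph{Step 1: making the centre invariant.} Suppose that $\Gamma(\C)$ is connected. Lemma~\ref{lem:invariant} gives an invariant symplectic surface of the same genus and class which meets $L$.

Otherwise $k=\R$ and $\Gamma(\C)=\Gamma_1\sqcup\sigma\Gamma_1$. A generic small perturbation $\Gamma_1'$ of $\Gamma_1$ is disjoint from $\tau\Gamma_1'$. By (b), the surfaces $\tau\Gamma'_1$ and $\sigma\Gamma_1$ have the same class.

In both cases we conjugate $\tau$ by the diffeomorphism of Lemma~\ref{lem:isotopy}. This preserves (a) and (b). Writing $\Gamma$ for $\Gamma(\C)$, we now have $\tau\Gamma=\Gamma$, and either $\Gamma$ is connected and meets $L$, or $\tau$ exchanges its two components.

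\emph{Step 2: a family of blow-ups.} We compare the complex blow-up with an equivariant symplectic blow-up; compare \cite{McD}. Let $N=(T\Gamma)^\omega$. Join the given complex structure $J_0$ on $N$, through compatible structures $J_t$, to a structure $J_1$ which anticommutes with $d\tau$. An equivariant tubular neighbourhood gives a retraction $r\colon U\to\Gamma$ and a tautological section $s_1$ of $r^*N$.

If $f=(f_1,f_2)$ are local holomorphic equations of $\Gamma$, then $x\mapsto(df|_{N_{r(x)}})^{-1}f(x)$ is a local section of $r^*N$. Patch these by a partition of unity to a section $s_0$. Locally $s_0=Af$, where $A$ is smooth, $J_0$-linear and invertible near $\Gamma$. The sections $s_t=(1-t)s_0+ts_1$ vanish on $\Gamma$ with normal derivative the identity. After shrinking $U$, replace it by
\[
\{(x,\lambda): x\in U,\ \lambda\subset N_{r(x)}\text{ a $J_t$-complex line},\ s_t(x)\in\lambda\}.
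\]
This gives a smooth family of closed manifolds $\pi_t\colon M_t\to M$, with exceptional sphere bundles $E_t\to\Gamma$. The relation $s_0=Af$ identifies $M_0$ with $\tilde X(\C)$, and $\tau$ lifts to an involution $\tilde\tau$ of $M_1$.

\emph{Step 3: symplectic forms.} Consider closed $2$-forms on $M_t$ of class $-[E_t]$ which are positive on the fibres of $E_t\to\Gamma$. They form a convex set, and the curvature of a suitable connection on $\O(-E_t)$ gives a smooth family $\eta_t$ of them. By convexity we may take $\eta_0$ of type $(1,1)$ and, by averaging, $\tilde\tau^*\eta_1=-\eta_1$.

At a point $(x,\lambda)\in E_t$, the kernel of $d\pi_t$ is tangent to the fibre, and the image is the symplectic subspace $T_x\Gamma\oplus\lambda$. Hence $\pi_t^*\omega^2\wedge\eta_t>0$ near $E_t$. Moreover $\pi_t^*\omega^3$ is nonnegative, and positive off $E_t$. So for small $\varepsilon>0$ all the forms $\pi_t^*\omega+\varepsilon\eta_t$ are symplectic. The first is K\"ahler, the last is $\tilde\tau$-anti-invariant, and their class is constant. By Moser's theorem, $\tilde\tau$ becomes an antisymplectic involution of $\tilde X(\C)$ for a K\"ahler form.

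\emph{Step 4: the conditions.} The fixed locus of $\tilde\tau$ maps onto $M^\tau$, and the fibres are points or circles. It is therefore disconnected, and has one component $\tilde L$ over $L$. The group $H_2(\tilde X(\C),\Z)$ is the direct sum of $\pi^!H_2(M,\Z)$ and the span of the exceptional fibre $\ell$, or of the two fibres $\ell_1,\ell_2$. Condition (b) follows from Step~1.

A disc with boundary on $L$ can be moved off $\Gamma$, so $\pi^!R(L)\subset R(\tilde L)$. If $\Gamma$ is connected, the fibre over a point of $\Gamma\cap L$ is the double of a disc with boundary on $\tilde L$, so $\ell\in R(\tilde L)$. Otherwise $\ell_1+\ell_2=\ell_1-\tilde\tau_*\ell_1\in R(\tilde L)$. For a curve $C\subset\tilde X$ defined over $k$, the class $[C]-\pi^!\pi_*[C]$ is a multiple of $\ell$, respectively of $\ell_1+\ell_2$. This proves (a).
\end{proof}

\begin{theorem}\label{thm:obs}
An obstructed threefold is not rational over $k$.
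\end{theorem}

\begin{proof}
Suppose that $X$ is obstructed and rational. By Hironaka's theorem there is a tower $X_n\to\dots\to X_0=X$ of blow-ups of closed points and smooth curves, with a birational morphism $X_n\to\P^3_k$.

Any such tower is dominated by a tower of blow-ups of smooth curves only. We argue by induction on $n$, and may assume that the first centre is a point $x$, with exceptional divisor $E$. Let $\tilde C\subset X_1$ be a general intersection of two members of $|A-E|$, where $A$ is sufficiently ample on $X$. It is the strict transform of a smooth curve $C\ni x$, and it misses the images of all later centres. The blow-up $X_1'$ of $X_1$ along $\tilde C$ is the blow-up of the ideal $\mathfrak m_xI_C$. So it is also obtained from $X$ by blowing up $C$ and then the fibre over $x$. Now apply the induction hypothesis to $X_n\times_{X_1}X_1'\to X_1'$.

By Proposition~\ref{prop:blowup}, we obtain an obstructed threefold $W$ with a birational morphism $f\colon W\to\P^3_k$. It is an isomorphism over a neighbourhood of a general line $\lambda$ defined over $k$. Let $\beta$ be the class of $f^{-1}(\lambda)$. Then $c_1(\beta)=4$, and $\tau_*\beta=-\beta$ by (a). The image under $f$ of a stable map of class $\beta$ through two points of $f^{-1}(\lambda)$ is a line through two points of $\lambda$. So the only such map is $f^{-1}(\lambda)$ itself. It is regular, since its normal bundle is $\O(1)^{\oplus2}$. Thus $N_\beta$ is odd, contrary to Lemma~\ref{lem:parity}.
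\end{proof}

\subsection{Real line bundles}

Let $Y$ be a smooth real variety and $L$ a component of $Y(\R)$. The real points of a line bundle $D\in\Pic(Y)$ form a real line bundle on $Y(\R)$. Denote its first Stiefel--Whitney class by $w(D)\in H^1(Y(\R),\Z/2)$, and put
\[
P(L)=\{D\in\Pic(Y): w(D)|_L=0\}.
\]
This subgroup contains the \emph{norms} $D+\bar D$, where $D\in\Pic(Y_\C)$.

\begin{lemma}\label{lem:dual}
Let $Y$ be a smooth rationally connected real threefold with $H_2=H_2(Y(\C),\Z)$ torsion free. Then, for $\tau=\sigma$,
\[
R(L)=\{\beta\in H_2^G : D\cdot\beta\text{ is even for all }D\in P(L)\}.
\]
\end{lemma}

\begin{proof}
Intersection modulo $2$ is a perfect pairing between $H_2^G$ modulo norms and $\Pic(Y)$ modulo norms. This can be checked on the three indecomposable $G$-lattices. The group $R(L)$ lies between the norms and $H_2^G$. For $c\in H_2(Y(\C),L;\Z)$, the number $D\cdot(c-\sigma_*c)$ is the Maslov index of $D$ on $c$, so it is congruent to $\langle w(D),\partial c\rangle$. As $Y(\C)$ is simply connected, $\partial c$ runs over all of $H_1(L,\Z)$. So the annihilator of $R(L)$ is $P(L)$, and the lemma follows.
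\end{proof}

\section{Real Fano threefolds with disconnected real locus}\label{sec:ex}

Let $\mathcal N$ be the set of the seventeen families
\[
1.1\text{--}1.5,\ \ 1.7,\ \ 1.11\text{--}1.13,\ \ 2.1\text{--}2.3,\ \ 2.5,\ \ 2.6,\ \ 2.8,\ \ 2.11,\ \ 3.1 .
\]
We deal with these and with twelve further families. We first name some divisor classes, using the descriptions in \cite{MM,Mat}.
\begin{itemize}
\item In family 1.8, put $H=-K$. In family 1.14, of intersections of two quadrics, $H$ is the hyperplane class. Families 2.10 and 2.16 are blow-ups of family 1.14, and $H$ denotes the pull-back.
\item Members of families 2.18, 3.2 and 3.4 are quadric surface bundles over $\P^1$ or blow-ups of such bundles. The class of a fibre is $F$.
\item In families 2.6, 2.12, 3.1, 3.3 and 4.1 there is a finite map to a product of projective spaces, and the hyperplane classes $H_i$ of the factors span the nef cone.
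\item Members of families 3.9 and 4.2 are conic bundles
\begin{equation}\label{eq:conic}
\{uv=fz^2\}\subset\P_B(\cL\oplus\cL\oplus\O),\qquad f\in H^0(B,\cL^{\otimes2}),
\end{equation}
with $(B,\cL)=(\P^2,\O(2))$ and $(\P^1\times\P^1,\O(1,1))$ respectively. The divisor $z=0$ consists of two sections $S_1,S_2$, and the Picard group is $\Pic(B)\oplus\Z S_1\oplus\Z S_2$. In family 4.2 the rulings of $B$ are $H_1,H_2$.
\end{itemize}

The Galois group permutes the extremal rays and preserves their types. In the families of the third item it can permute the $H_i$ coming from factors of equal dimension. For \eqref{eq:conic}, the Mori cone is spanned by the components of a singular fibre and the lines in $S_1$ and $S_2$. So $G$ can only exchange $S_1$ with $S_2$, or $H_1$ with $H_2$, or both. The real form $u^2+v^2=fz^2$ exchanges the sections. In all other families of this section the action is trivial. For Picard rank two see \cite{Pro}; in family 3.2 the two del Pezzo fibrations have different degrees, and in family 3.4 the three rays have different targets.

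\begin{definition}
A smooth real Fano threefold is \emph{full} if its real locus is disconnected and has a component $L$ such that $P(L)$ consists of the norms only.
\end{definition}

\begin{proposition}\label{prop:examples}
There exist smooth real Fano threefolds $Y$ with disconnected real locus of each of the following kinds.
\begin{enumerate}
\item A full member with trivial Galois action, in every family of $\mathcal N$.
\item A full member with nontrivial action in families 2.6, 2.12, 3.1, 3.3 and 3.9; with a double transposition in family 4.1; and with both pairs exchanged in family 4.2.
\item A member of family 1.8, of family 1.14, and of family 4.2 with only $S_1,S_2$ exchanged.
\item Members of families 2.10 and 2.16 with $P(L)\subset\Z H+2\Pic(Y)$ for some $L$.
\item Members of families 2.18, 3.2 and 3.4 with $P(L)\subset\Z F+2\Pic(Y)$ for some $L$.
\end{enumerate}
\end{proposition}

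Disconnected examples in several of these families appear in \cite{FM,JJ,CTZ}, but we need control of $P(L)$. The proof occupies the rest of the section. In each case we bound $P(L)$ by exhibiting loops in $L$.

On $\P^n(\R)$ or $\P^n(\C)$ put $t=1-|x_0|^2/|x|^2$ and $\psi(t)=(3t-1)(3t-2)$. Let $Q$ be the quadric $x_0^2=x_1^2+x_2^2+x_3^2$, and let $h=x_3/x_0$ be the height function on $Q(\R)=S^2$. Expressions in $t$ and $h$ are made homogeneous of the required degree by powers of their denominators.

\subsection{Complete intersections}

\begin{lemma}\label{lem:perturb}
Let $Y_0$ be cut out in a smooth real variety $Z$ by real sections of very ample line bundles. Suppose that $Y_0(\R)$ is disconnected and contains a set $K$, a point or a wedge of circles, along which the equations have independent differentials. Then some small perturbation $Y$ is a smooth complete intersection, $Y(\R)$ is disconnected, and $Y(\R)$ contains a copy of $K$ homotopic to it in $Z(\R)$.
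\end{lemma}

\begin{proof}
Choose $p$ in a component not containing $K$. A small perturbation vanishing at $p$ makes the differentials independent at $p$. A much smaller general one makes $Y$ smooth. The real locus stays in a small neighbourhood of $Y_0(\R)$. By the implicit function theorem, it contains points near $p$ and a copy of $K$.
\end{proof}

The first examples have an isolated real point $p$. In projective space $p=e_0$, in $\Gr(2,n)$ it is $e_1\wedge e_2$, and in $\P^2\times\P^2$ it is $(e_0,e_0)$. On $\LGr(3,6)$ we use the chart of symmetric matrices $A$; here $p$ is $A=0$, and $\infty$ is the origin of the chart $A^{-1}$. We let $\Lambda\subset\Gr(2,n)$ be the line through $e_3\wedge e_4$ and $e_3\wedge e_5$, and $\lambda\subset\P^2$ the line through $e_1$ and $e_2$.

\begin{center}\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}lllll@{}}
\toprule
Family & $Z$ & First equation $g$ & $K$ & Other degrees\\
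\midrule
1.2 & $\P^4$ & $(x_0^2+x_1x_2+x_3x_4)\sum_{i\ge1}x_i^2$ & $\langle e_1,e_3\rangle$ & \\
1.3 & $\P^5$ & $x_0\sum_{i\ge1}x_i^2$ & $\langle e_1,e_2\rangle$ & $2$\\
1.4 & $\P^6$ & $x_1^2+\dots+x_4^2+x_1x_5+x_2x_6$ & $\langle e_5,e_6\rangle$ & $2,2$\\
1.5 & $\Gr(2,5)$ & $\sum_{i\le2<j}p_{ij}^2+p_{13}p_{34}+p_{23}p_{35}$ & $\Lambda$ & $1,1$\\
1.7 & $\Gr(2,6)$ & $p_{36}+p_{45}$ & $\Lambda$ & $1,1,1,1$\\
1.8 & $\LGr(3,6)$ & $\tr\wedge^2A$ & $\infty$ & $1,1$\\
1.13 & $\P^4$ & $x_0\sum_{i\ge1}x_i^2$ & $\langle e_1,e_2\rangle$ & \\
1.14 & $\P^5$ & $x_1^2+\dots+x_4^2+x_1x_5$ & $e_5$ & $2$\\
2.6 & $\P^2\times\P^2$ & $x_0(x_0+x_1)(y_1^2+y_2^2)$ & $(\lambda\times e_1)$ & \\
 & & \quad${}+y_0(y_0+y_1)(x_1^2+x_2^2)$ & ${}\cup(e_1\times\lambda)$ & \\
\bottomrule
\end{tabular}
\end{center}

In each row $g$ vanishes on $K$, and $dg$ vanishes nowhere on $K(\R)$. Also $g$ vanishes to order two at $p$, and its Hessian is definite on some real $4$-plane. For family 1.7 the Hessian is a symplectic pairing $\Omega(u,v)$ of $u,v\in\R^4$, which is definite on the graph of a compatible complex structure. For family 1.8 it is definite on traceless matrices.

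We choose the other $\dim Z-4$ equations among those vanishing at $p$ and on $K$. These generate the cotangent space at $p$ and the conormal bundle of $K$. So for a nonempty open set of choices their common tangent space at $p$ is a definite $4$-plane, and then $p$ is isolated in $Y_0(\R)$. At a given point of $K$, dependence of all the differentials is a condition of codimension at least three. For a general choice it therefore occurs nowhere on $K(\R)$.

Lemma~\ref{lem:perturb} now applies, and $\Pic(Y_\C)=\Pic(Z_\C)$ by the Lefschetz theorem. Except in families 1.8 and 1.14, the loops in $K(\R)$ detect $\Pic(Y)/2$, so $Y$ is full.

For nontrivial actions we apply Lemma~\ref{lem:perturb} to the following sets, each of which has two components. In the first two cases $Z$ is the Weil restriction of $\P^n_\C$, so that $Z(\R)=\P^n(\C)$.
\begin{itemize}
\item Family 2.6: the set $\psi(t)=0$ in $\P^2(\C)$.
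\item Family 2.12: the set in $\P^3(\C)$ defined by the Hermitian forms $\operatorname{Re}(z_0\bar z_1)$, $\operatorname{Im}(z_0\bar z_1)$ and $|z_0|^2+|z_1|^2-|z_2|^2-|z_3|^2$.
\item Family 4.1: the set $2hh'=1$ in $(Q\times Q)(\R)$.
\item Family 3.3: the set $2h(2t-1)=1$ in $(Q\times\P^2)(\R)$.
\end{itemize}
In the first three cases every invariant class is a norm, and we let $K$ be a general point. In the last we take $K=\{x\}\times\lambda(\R)$ with $h(x)=\frac12$. All four threefolds are full.

\subsection{Double covers and conic bundles}

Let $Y$ be given by $u^2=f$, or by $u^2+v^2=fz^2$, over a base $B$, where $f$ is a real section of the square of a line bundle. Suppose that $f>0$ on a compact connected set $K\subset B(\R)$ and at a point $p$, and that $f<0$ on a compact set separating $K$ from $p$. These conditions are open, so after a perturbation $Y$ is smooth and $Y(\R)$ is disconnected.

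Let $\Omega$ be the component of $\{f\geq0\}$ containing $K$. Paths in $\Omega$ lift to $Y(\R)$, and there is exactly one real point over each point of $\partial\Omega$. So the preimage $L$ of $\Omega$ is connected, and loops based on $\partial\Omega$ lift to loops. Thus a class of $\Pic(B)$ with $w|_K\neq0$ does not lie in $P(L)$. We make the following choices.
\begin{itemize}
\item Families 1.1 and 1.12 ($B=\P^3$), 2.2 ($B=\P^1\times\P^2$) and 3.9 ($B=\P^2$). Take $f=\psi(t)$, with $t$ on the last factor, and $K=\{t=1\}$. We have $f>0$ for $t=0$ and $f<0$ for $t=\frac25$.
\item Family 2.8. Here $B$ is the blow-up at $e_0$ of $\P^3$ with coordinates $(x_0:y)$. With $t=t(y)$, take $f=x_0^2|y|^2(2t-1)+|y|^4\psi(t)$. It is positive on the Klein bottle $K=\{t=1\}$ and at $x_0=t=0$, and negative for $t=\frac25$.
\item Family 1.11. Take $u^2=f=z(z^2-|x|^4)$ in $\P(1,1,1,2,3)$, and put $\zeta=z/|x|^2$. Then $f>0$ on $K=\{\zeta=-\frac12\}\cong\P^2(\R)$ and for $\zeta=2$, while $f<0$ for $\zeta=-2$ and $\zeta=\frac12$. The set $\Omega$ avoids the singular point of $B=\P(1,1,1,2)$.
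\item Family 3.1 with $B=(\P^1)^3$. Take $f=1-13\sum_it_i\prod_{j\ne i}(1-t_j)$. It equals $1$ at $t_1=t_2=t_3=0$ and on the union $K$ of the three circles where two of the $t_i$ equal $1$. For $t_1+t_2+t_3=1$, one term of the sum is at least $\frac1{12}$, so $f<0$.
\item Family 3.1 with $B=Q\times\P^1$, and family 4.2 with $B=Q$. Take $f=4h^2-1$ and $K=\{h=1\}$.
\end{itemize}
In each case $K$ detects $\Pic(Y)$ modulo norms, so $Y$ is full. The remaining member of family 4.2 in (3) is given by $B=\P^1\times\P^1$ and $f=4(2t_1-1)(2t_2-1)-1$.

\subsection{Quadric bundles and blow-ups}

Now $t$ denotes an affine coordinate on $\P^1$. For family 2.18 take
\[
u^2=t(2-t)y_0^2+(t-1)(3-t)y_1^2+(t-4)(5-t)y_2^2 .
\]
The discriminant has simple roots, so the threefold is smooth. Its real locus maps onto $[0,3]\cup[4,5]$. The fibre at $t=\frac32$ contains real lines, so the component containing it satisfies (5).

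Let $Y$ be the blow-up of a real threefold $Y'$ along a geometrically connected smooth real curve which meets a component $L'$ of $Y'(\R)$. The real loci have the same number of components. Let $L$ be the one over $L'$, and let $E$ be the exceptional divisor. Loops in $L'$ can be moved off the centre, and $L$ contains a real exceptional fibre. Hence
\begin{equation}\label{eq:P}
P(L)\subset P(L')\oplus2\Z E .
\end{equation}
This gives the remaining examples.
\begin{itemize}
\item Families 2.1, 2.3, 2.5 and 2.10. Start from our members of families 1.11, 1.12, 1.13 and 1.14. Blow up the intersection of two general members of $|-\frac12K|$ through a general point of $L'$.
\item Family 2.11. Our cubic threefold contains a real line, because a real cubic surface does. On the component $L'$ containing this line we have $P(L')=2\Pic(Y')$. Blow up the line.
\item Family 2.16. Let $x$ be a general real point of our member $Y'$ of family 1.14. Along the pencil of quadrics the signature passes from $(a,b)$ to $(b,a)$ in single steps, so some member has signature $(3,3)$. A general real plane through $x$ in this quadric contains none of the finitely many lines of $Y'$ through $x$. It therefore cuts out a smooth conic through $x$, which we blow up.
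\item Family 3.4. In our member of family 2.18, blow up the fibre of the map to $\P^2$ through a general point of $L'$.
\item Family 3.2. We use the quadric bundle of \cite[Propositions~3.11 and~4.12]{FM},
\[
(1+t)y_0^2+(1+2t)y_1^2+t(t-1)(t-2)y_2^2+(t-3)(t-4)y_3^2=0,
\]
whose blow-up along the bisection $y_2=y_3=0$ lies in family 3.2. The form is definite at $t=\frac12$ and $t=\frac52$, and indefinite at $t=-\frac34$ and $t=\frac32$. So the real locus is disconnected. The fibre at $t=-\frac34$ contains real lines and real points of the bisection, and (5) follows from \eqref{eq:P}.
\end{itemize}
This completes the proof of Proposition~\ref{prop:examples}.\qed

\section{A refined count of components and the rationality criterion}\label{sec:crit}

\subsection{The invariant $s^*_X$}

A \emph{polarized deformation} between two smooth complex varieties is a chain of paths in the bases of smooth projective families which joins them, together with relatively ample classes which agree where the families meet. Parallel transport identifies the cohomology groups of the two varieties.

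\begin{definition}\label{def:comp}
Let $X$ and $Y$ be smooth rationally connected real threefolds with real points. We call $Y$ a \emph{companion} of $X$ if there is a polarized deformation from $X_\C$ to $Y_\C$ such that:
\begin{enumerate}
\item the identification $\Pic(X_\C)=\Pic(Y_\C)$ is $G$-equivariant, and the polarization is $G$-invariant;
\item $P(L)\subset P(L')$ for some components $L$ of $Y(\R)$ and $L'$ of $X(\R)$.
\end{enumerate}
We let $s^*_X$ be the maximum of $\#\pi_0(Y(\R))$ over the companions $Y$ of $X$.
\end{definition}

As $X$ is its own companion, $\#\pi_0(X(\R))\le s^*_X\le s_X$.

Two Fano threefolds in the same family are joined by a deformation polarized by $-K$. The nef cone is constant along it \cite{Wis}, so it respects the classes named in Section~\ref{sec:ex}, up to their numbering. In families 3.1 and 4.1 any numbering of the $H_i$ can be realized, by moving in the linear system on $(\P^1)^n$. In particular, a full threefold from Proposition~\ref{prop:examples} is a companion of every member of its family which has a real point and the same kind of Galois action.

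\begin{theorem}\label{thm:nec}
If a smooth real threefold $X$ is rational over $\R$, then $s^*_X=1$.
\end{theorem}

\begin{proof}
Suppose that $Y$ is a companion with disconnected real locus. Choose K\"ahler forms on $X(\C)$ and $Y(\C)$ in the polarizing class, the second anti-invariant under conjugation. By the theorems of Ehresmann and Moser, parallel transport is induced by a symplectomorphism. Let $\tau$ be the involution of $X(\C)$ which corresponds to conjugation on $Y(\C)$. Since $X_\C$ is rational, $H_2$ is torsion free. So (1) of Definition~\ref{def:comp} gives condition (b) of Definition~\ref{def:obs}.

The real locus of $X$ is connected, so $w(D)$ vanishes on $X(\R)$ for every $D\in P(L)$. The degree of $D$ on a real curve $C\subset X$ is congruent modulo $2$ to the value of $w(D)$ on the real locus of the normalization of $C$. It is thus even, and $[C]\in R(L)$ by Lemma~\ref{lem:dual}. Hence $X$ is obstructed, contrary to Theorem~\ref{thm:obs}.
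\end{proof}

\subsection{The criterion}

\begin{theorem}\label{thm:main}
Let $X$ be a smooth real Fano threefold with $X(\R)\neq\varnothing$. The following are equivalent:
\begin{enumerate}
\item $X$ is rational over $\R$;
\item $s^*_X=1$;
\item $X$ satisfies the condition listed for its family in Table~\ref{tab:recap}.
\end{enumerate}
\end{theorem}

The Galois action and the map $w$ are constant in a real deformation, so the theorem has the following consequence.

\begin{corollary}
In a smooth family of real Fano threefolds over a base $T$, the set of points of $T(\R)$ with $\R$-rational fibre is a union of connected components.
\end{corollary}

\subsection{The proof of Theorem~\ref{thm:main}}

Theorem~\ref{thm:nec} gives $(1)\Rightarrow(2)$.

To prove $(2)\Rightarrow(3)$, suppose that the condition of the table fails. We find a companion with disconnected real locus. In families 7.1--10.1 we take $X$ itself. In the families of $\mathcal N$ and in families 2.12, 3.3, 3.9 and 4.1, we take the full threefold with the same Galois action from Proposition~\ref{prop:examples}. In families 1.8, 1.14 and 4.2 we have $P(L')=\Pic(X)$, so any disconnected member with the same action will do. In families 2.10 and 2.16 we have $P(L')\supset\Z H+2\Pic(X)$. In families 2.18, 3.2 and 3.4 we have $P(L')\supset\Z F+2\Pic(X)$. For these we use parts (4) and (5) of the proposition.

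It remains to prove $(3)\Rightarrow(1)$. Assume that $X$ satisfies the condition of the table. We use repeatedly that the contraction of a $G$-invariant face of the Mori cone is defined over $\R$, and that its target has a real point. We also use three general facts.
\begin{itemize}
\item[(A)] A form of a $\P^1$-bundle over a smooth $\R$-rational surface $S$ is rational if it has a real point. Indeed $\Br(S)=\Br(\R)$.
\item[(B)] A form of a smooth projective toric variety is rational if it has a real point. Indeed, a maximal real torus of its automorphism group has a dense orbit, this orbit has a real point, and real tori are rational.
\item[(C)] Suppose that the generic fibre of $X\to\P^1$ is birational to a smooth quadric surface over $\R(t)$, and that $w$ does not vanish on the class of a fibre. Then $X$ is rational. Indeed, $X(\R)\to\P^1(\R)$ is then surjective, so the quadratic form is indefinite for almost all real $t$. By Witt's theorem \cite{Wit} it is isotropic over $\R(t)$.
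\end{itemize}
For the families in which no condition is needed, we follow the method of \cite[\S4.3]{FM}.

\subsubsection{$\rho(X_\C)=1$}

Families 1.6, 1.10 and 1.15--1.17 are covered by \cite[Theorem~1.1]{KP23}, and family 1.9 by \cite[Corollary~3.5]{FM}.

In families 1.14 and 1.8, let $\mathrm F_d$ be the Hilbert scheme of genus zero curves of degree $d=1$ and $d=3$ respectively. Kuznetsov and Prokhorov prove that $X$ is rational if $\mathrm F_d(\R)\neq\varnothing$. They also prove that the Abel--Jacobi map from $(\mathrm F_d)_\C$ to the intermediate Jacobian is an isomorphism \cite[Theorem~1.1, \S1.3, \S9]{KP23}.

Since $w(H)\ne0$, Lemma~\ref{lem:dual} gives $R(L)=H_2(X(\C),\Z)$ for some $L$. So the class of degree $d$ is represented by a smooth cycle $z$ with $\sigma_*z=-z$. For $C\in\mathrm F_d(\C)$, choose a chain with boundary $C-z$, and integrate over it the harmonic $3$-forms of a $\sigma$-invariant K\"ahler metric. This defines
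\[
a\colon \mathrm F_d(\C)\to H_3(X(\C),\R)/H_3(X(\C),\Z).
\]
The map $a$ is a translate of the Abel--Jacobi map, hence bijective, and $a(\bar C)=-\sigma_*a(C)$. Therefore $a^{-1}(0)$ is a real point, and $X$ is rational.

\subsubsection{$\rho(X_\C)=2$}

If $G$ acts nontrivially, then by \cite{Pro} and our assumption $X$ lies in family 2.21 or 2.32. It is rational by \cite[Theorem~1.2]{KP24}. Otherwise both extremal contractions are real. Families 2.10 and 2.16 reduce to family 1.14, and (C) applies to family 2.18. In every other family outside $\mathcal N$, the threefold $X_\C$ is a blow-up of a member of families 1.15--1.17, or a $\P^1$-bundle over $\P^2$. We conclude by the previous case or by (A).

\subsubsection{$\rho(X_\C)=3,4,5$}

Fact (C) applies to families 3.2 and 3.4. In family 3.3 the action is trivial, so $X$ is a blow-up of $\P^1\times\P^2$. In family 4.1 some factor is invariant, and forgetting it gives a birational morphism to a form of $(\P^1)^3$.

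In families 3.9 and 4.2, if $S_1$ is real, then $X$ is a conic bundle with a section over a rational surface. There remains family 4.2 with $S_1,S_2$ exchanged and $w\neq0$. As $w$ vanishes on norms, $H_1$ and $H_2$ are invariant and $w(H_i)\ne0$ for some $i$. Contracting $S_1+S_2$ turns the generic fibre of $|H_i|$ into a quadric surface, embedded by $H_{3-i}+S_1+S_2$. So (C) applies.

Families 3.25--3.31, 4.9--4.12, 5.2 and 5.3 are toric, and (B) applies. For the rest we use Matsuki's description of the extremal rays \cite{Mat}. In the following table, the number of rays of $X_\C$ whose contraction is a blow-down to the indicated family is one, except in families 3.13 and 5.1, where it is three.

\begin{center}\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{@{}ll@{\qquad\qquad}ll@{}}
\toprule
Family of $X$ & Target & Family of $X$ & Target\\
\midrule
3.7, 3.13, 3.16, 3.20, 3.24 & 2.32 & 4.3, 4.6, 4.8, 4.13 & 3.27\\
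3.6, 3.12, 3.18 & 2.33 & 4.4 & 3.19\\
3.5, 3.8, 3.11, 3.15, 3.21, 3.22 & 2.34 & 4.5 & 3.31\\
3.14, 3.23 & 2.35 & 5.1 & 4.12\\
\bottomrule
\end{tabular}
\end{center}

As this number is odd, one of these contractions is real. In families 3.10, 3.19 and 4.7 there are exactly two rays with target in family 2.29, 2.30 and 3.24 respectively. They span an invariant face. Its contraction is birational onto a quadric in the first two cases, and onto a member of family 2.32 in the third. All these targets are rational, by induction on the Picard rank. Finally, in family 3.17 there is a unique $\P^1$-bundle structure, with base $\P^1\times\P^1$, and (A) applies.

\subsubsection{$\rho(X_\C)\ge6$}

Here $X=\P^1\times S$ for a real del Pezzo surface $S$ of degree at most five \cite[Lemma~4.5]{FM}. In degree five $S$ is always rational. In lower degree $S(\R)$ is connected by assumption, so $S$ is rational by Comessatti's theorem. This completes the proof of Theorem~\ref{thm:main}.\qed

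\subsection{Beyond Fano threefolds}

The next lemma is an elementary form of an argument with Viro homomorphisms; compare \cite{DIK}.

\begin{lemma}\label{lem:conn}
Let $Y$ be a smooth real threefold such that $M=Y(\C)$ is simply connected, $H_3(M,\Z/2)=0$, and $H_2(M,\Z)$ has a basis permuted by $G$. Then $Y(\R)$ is empty or connected.
\end{lemma}

\begin{proof}
Suppose that $p,q$ lie in different components. Give $S^j\subset\R\times\R^j$ the involution $(x_0,x)\mapsto(x_0,-x)$. Its fixed set is $S^0$, and $S^j$ is obtained from $S^{j-1}$ by attaching two cells which it exchanges. As $M$ is simply connected, the map $S^0\to\{p,q\}$ extends equivariantly to $S^2$.

The class $c\in\pi_2(M)=H_2(M,\Z)$ of the extension satisfies $\sigma_*c=c$. Changing the extension adds an arbitrary class $y+\sigma_*y$. Since $-\sigma_*$ permutes a basis, $\ker(1-\sigma_*)=\operatorname{im}(1+\sigma_*)$. We may thus assume $c=0$, and extend to an equivariant map $\phi\colon S^3\to M$.

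Let $L$ be the component containing $p$. After an equivariant homotopy, $\phi$ maps a neighbourhood of each fixed point isomorphically onto a normal disc of $Y(\R)$. The involution is free elsewhere, so we can also make $\phi$ transverse to $L$. Then $\phi^{-1}(L)$ is a finite invariant set with exactly one fixed point. So $L$ has odd intersection number with $\phi$, contrary to $H_3(M,\Z/2)=0$.
\end{proof}

Let $f=0$ be a nodal real plane curve of even degree $d\ge12$ with normalization $\P^1_\R$. Let $B$ be the blow-up of $\P^2$ at the nodes, with line class $H$ and geometric exceptional curves $e_i$. Put $\cL=\frac d2H-\sum e_i$, so that the strict transform of the curve is a smooth member of $|2\cL|$. Let $X\to B$ be the conic bundle $u^2+v^2=fz^2$, a real form of \eqref{eq:conic}. It is smooth and geometrically rational, and it has real points. Benoist and Pirutka \cite[Theorem~4.5]{BP} prove that it is not rational over $\R$.

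\begin{theorem}\label{thm:counter}
This irrational threefold satisfies $s_X=1$.
\end{theorem}

\begin{proof}
The variety $X_\C$ is the blow-up of a $\P^1$-bundle over $B_\C$ along a smooth rational curve. So it is simply connected, and its homology is torsion free and concentrated in even degrees. Its second cohomology group is $V=\Pic(B_\C)\oplus\Z S_1\oplus\Z S_2$. On a real form of any deformation, $G$ acts on $V$ preserving the cubic form and the canonical class. By Lemma~\ref{lem:conn}, it suffices to show that every automorphism $g$ of $V$ with these two properties permutes the basis $H,e_i,S_1,S_2$.

We have $S_1S_2=0$, $S_i|_{S_i}=-\cL$ and $K_X=K_B-S_1-S_2$. On $B$ we have $\cL^2=\frac14d^2-\frac12(d-1)(d-2)\neq0$. For $D=A+aS_1+bS_2\in V_\Q$, the quadratic form $q_D(D')=D\cdot D'^2$ is
\[
q_D(A'+a'S_1+b'S_2)=(a+b)A'^2+a'C_1\cdot(2A'-a'\cL)+b'C_2\cdot(2A'-b'\cL),
\]
where $C_1=A-a\cL$ and $C_2=A-b\cL$.

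We determine when $q_D$ has rank at most two. Restriction to $a'=b'=0$ shows that $a+b=0$. If $C_1$ and $C_2$ are independent, the rank is four. So $C_i=c_iC$ for some $C\ne0$. Then $q_D$ is a form in the three variables $a'$, $b'$, $C\cdot A'$, with determinant $c_1c_2(c_1+c_2)\,C\cdot\cL$. Put $T=S_1-S_2$. We conclude that the locus of rank at most two is the union of the subspace $\cL^\perp\subset\Pic(B_\C)_\Q$ and the three lines spanned by $T$ and $\cL\pm T$.

Now $T^3=0$ and $(\cL\pm T)^3=-6\cL^2\neq0$. So $g$ preserves $\cL^\perp$ and permutes the classes $\cL\pm T$. Hence it fixes $\cL$, preserves $\Pic(B_\C)$, and sends $T$ to $\pm T$. For $A,A'\in\Pic(B_\C)$ we have
\[
K_X\cdot A\cdot A'=-2A\cdot A',\qquad K_X^2\cdot A=-(4K_B+2\cL)\cdot A .
\]
So $g$ is an isometry of $\Pic(B_\C)$ which fixes $K_B$. It then fixes $S_1+S_2$, and therefore permutes $S_1$ and $S_2$. It also fixes $K_B+\cL=(\frac d2-3)H$. Thus it acts on $H^\perp=\bigoplus\Z e_i$ by a signed permutation which fixes $\sum e_i$, that is, by a permutation.
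\end{proof}

\subsection{Final remarks}

\begin{remark}
In the version of \cite{FM} that we have used, Propositions~4.11 and~4.13 count families 3.9 and 4.2 among those with $s_X=1$. The forms $u^2+v^2=fz^2$ of Section~\ref{sec:ex} show that these two families must be removed from that list. This does not affect the main theorem of \cite{FM}.
\end{remark}

\begin{remark}
The final table of \cite{FM} leaves open whether families 3.2, 3.3 and 4.1 contain irrational members with nonempty connected real locus. They do. For family 3.2, blow up the bisection in the second quadric bundle of \cite[Remark~3.12]{FM}; its real locus maps onto an interval, so $w(F)=0$. For families 3.3 and 4.1, perturb the equation $h=0$ in $Q\times\P^2$ and $Q\times Q$. The real loci are $S^1\times\P^2(\R)$ and $S^1\times S^2$.
\end{remark}

\begin{remark}
A full threefold with trivial Galois action has $R(L)=H_2$, by Lemma~\ref{lem:dual}. So Theorem~\ref{thm:obs} with $k=\C$ and Proposition~\ref{prop:examples}(1) show that every smooth \emph{complex} member of a family in $\mathcal N$ is irrational. For instance, smooth cubic threefolds are irrational because some real cubic threefold is disconnected. For most of these families the irrationality is classical. For ordinary members of family 1.5 it is proved in \cite{CCKKM} with the quantum connection.
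\end{remark}

\section{Recap Table}\label{sec:table}

Let $X$ be a smooth real Fano threefold with $X(\R)\neq\varnothing$. Table~\ref{tab:recap} gives the necessary and sufficient condition for $X$ to be rational over $\R$. The classes $H$, $F$ and $S_1$ are those of Section~\ref{sec:ex}, and $w\colon\Pic(X)\to H^1(X(\R),\Z/2)$ is the first Stiefel--Whitney class. In family 1.8 the condition says that $X(\R)$ is not orientable. By (C), the condition $w(F)\ne0$ says that $X(\R)\to\P^1(\R)$ is surjective.

\begin{table}[ht]\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{@{}>{\raggedright\arraybackslash}p{3.9cm}|>{\raggedright\arraybackslash}p{6.6cm}|>{\raggedright\arraybackslash}p{4.1cm}@{}}
\toprule
Family & Description of $X_\C$ & Condition for rationality\\
\midrule
1.1--1.5, 1.7, 1.11--1.13, 2.1--2.3, 2.5, 2.6, 2.8, 2.11, 3.1 & the families of $\mathcal N$ & never satisfied\\
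1.8 & linear section of $\LGr(3,6)$ & $w(H)\ne0$\\
1.14, 2.10, 2.16 & intersection of two quadrics, or its blow-up along an elliptic quartic or a conic & $w(H)\neq0$\\
2.18, 3.2, 3.4 & quadric surface bundle, or its blow-up & $w(F)\neq0$\\
2.12 & three $(1,1)$-divisors in $\P^3\times\P^3$ & $\rho(X)=2$\\
3.3 & $(1,1,2)$-divisor in $\P^1\times\P^1\times\P^2$ & $\rho(X)=3$\\
3.9 & $uv=fz^2$ over $\P^2$ & $\rho(X)=3$\\
4.1 & $(1,1,1,1)$-divisor in $(\P^1)^4$ & $\rho(X)\ge3$\\
4.2 & $uv=fz^2$ over $\P^1\times\P^1$ & $S_1$ is real, or $w\neq0$\\
7.1, 8.1, 9.1, 10.1 & $\P^1$ times a del Pezzo surface of degree $\le4$ & $X(\R)$ is connected\\
the other 72 families & & always satisfied\\
\bottomrule
\end{tabular}
\medskip
\caption{Rationality of smooth real Fano threefolds with a real point}\label{tab:recap}
\end{table}

\end{document}
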